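\documentclass[11pt]{amsart}
\usepackage{amssymb,stmaryrd}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bR}{\mathbf R}
\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\spt}{spt}
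\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Id}{Id}

\title[Semicalibrated currents without center manifolds]{Singularities and tangent cones of semicalibrated currents: a proof without center manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Minter, Parise, Skorobogatova and Spolaor that the interior singular set of an $m$-dimensional integral current semicalibrated by a $C^{2,\kappa}$ form is countably $(m-2)$-rectifiable, with a unique tangent cone at $\Hc^{m-2}$-almost every point. The proof uses no center manifold and no excess decay theorem near unions of planes. It also shows that the tangent cone is unique, and is approached at a power rate, outside a set of Hausdorff dimension at most $m-3$.
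\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the interior singularities of the following class of currents.

\begin{definition}
Let $m,n\ge2$. A \emph{semicalibration} is a $C^1$ $m$-form $\omega$ on $\R^{m+n}$ of comass at most one. An integral $m$-current $T$ is \emph{semicalibrated} by $\omega$ if $\omega(\vec T)=1$ holds $\|T\|$-almost everywhere.
\end{definition}

Points of $\spt T\setminus\spt\partial T$ are called interior. Such a point is regular if, near it, $T$ is a multiple of an embedded $C^1$ submanifold, which is then as smooth as $\omega$ allows. The other interior points form $\Sing(T)$. A set is countably $d$-rectifiable if countably many Lipschitz images of $\R^d$ cover it up to an $\Hc^d$-null set.

For area-minimizing currents the bound $\dim\Sing(T)\le m-2$ is due to Almgren \cite{Alm}, and was revisited by De Lellis and Spadaro \cite{DLS}. Spolaor \cite{Spo} proved it for semicalibrated currents. Rectifiability of the singular set and almost everywhere uniqueness of tangent cones were obtained for area minimizers by De Lellis, Minter and Skorobogatova \cite{DLSk,DMS}, and independently by Krummel and Wickramasekera \cite{KW12,KW34}. In the semicalibrated class, uniqueness at every point was proved by Pumberger and Rivi\`ere \cite{PR} for $m=2$, and by Bellettini \cite{Bel} for positive $(p,p)$-cycles. Minter, Parise, Skorobogatova and Spolaor adapted \cite{DLSk,DMS} to prove the following.

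\begin{theorem}[\cite{MPSS}]\label{t:main}
Let $T$ be an integral $m$-current in $\R^{m+n}$, semicalibrated by a form of class $C^{2,\kappa}$ with $\kappa\in(0,1)$. Then $\Sing(T)$ is countably $(m-2)$-rectifiable, and $T$ has a unique tangent cone at $\Hc^{m-2}$-almost every point of $\Sing(T)$.
\end{theorem}

The proofs of rectifiability just mentioned all use center manifolds, although \cite{KW34} needs them only at points of planar frequency two. Our purpose is to prove Theorem \ref{t:main} directly. The first step is a stronger uniqueness statement, of which we know no earlier proof. Here $T_{p,r}$ is the image of $T$ under $z\mapsto(z-p)/r$.

\begin{theorem}\label{t:unique}
Let $m\ge3$ and let $T$ be semicalibrated by a $C^1$ form. At every interior point $p$ outside a set of Hausdorff dimension at most $m-3$, the density $\Theta(T,p)$ is an integer and $T$ has a unique tangent cone $T_p$. Moreover there are $C,a>0$, depending on $p$, such that for small $r$
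\begin{equation}\label{e:rate}
\big|\,\|T_{p,r}\|(g)-\|T_p\|(g)\big|\le Cr^{a}\|g\|_{C^1}\qquad\text{for all }g\in C^1_c(\bB_1).
\end{equation}
\end{theorem}

\subsection{Structure of the article and comparison to earlier work}
Part \ref{pt:1} proves Theorem \ref{t:unique}. Part \ref{pt:2} proves that the singular points at which $T$ approaches a plane at a power rate form a rectifiable set. The differences from \cite{MPSS} are as follows.
\begin{itemize}
\item Calibrated planes through a fixed $(m-2)$-plane are complex lines in the quotient. This gives a direct bound for the distance of the mass ratio from the integers (Proposition \ref{p:quant}). That bound and a counting argument replace the excess decay theorem near unions of planes and the whole analysis of points of singularity degree one.
\item We measure the frequency on $T$ itself, relative to an exact solution of the equation for the mean curvature. To pass to the next scale we solve one Dirichlet problem. This replaces center manifolds, normal approximations and intervals of flattening.
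\item The only blow-up in Part \ref{pt:2} is a pair of scalar measures. No regularity theory for Dir-minimizers enters our arguments.
\end{itemize}
Besides textbook material we use Theorems \ref{t:lip} and \ref{t:jones} below, each once. We use no result of \cite{MPSS,DLSk,DMS,Spo}. The Minkowski content bounds of \cite{MPSS} are not part of Theorem \ref{t:main}, and we do not recover them. Part \ref{pt:1} needs the semicalibration and does not apply to general area minimizers.

Several ideas come from elsewhere. Slicing and the Hopf fibration were used for uniqueness of tangent cones in \cite{PR}, and our counting of scales is that of Cheeger and Naber \cite{CN}. Proving decay first and then using a frequency defined on the current is the strategy of \cite{KW12}. Brena and Decio \cite{BD} proved unique continuation relative to a fixed minimal surface. Height and tilt estimates relative to minimal graphs, and the correction of such a graph by the average of the sheets, appear in the work of Brena, De Lellis and Franceschini \cite{BDF}.

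The closest antecedent of Part \ref{pt:2} is \cite{OAI}, on stationary varifolds. It uses minimal fits, a polynomially weighted frequency and measure-valued blow-ups. There the fits are glued into one reference surface, whereas here they are never glued. Finally, the passage from frequency pinching to Jones' numbers follows \cite{NV,DLMSV,DLSk}.

\section{Preliminaries and notation}

Balls in $\R^{m+n}$ are denoted by $\bB_r(p)$ and balls in $\R^m$ by $B_r$. We write $S=S(z)$ for the orthogonal projection onto the tangent plane of $T$ at $z$, and $v^\perp=v-Sv$. Integrals over subsets of $\R^{m+n}$ are taken with respect to $\|T\|$. We set $\psi(t)=(1-t)_+^3$. Since all statements are local, we may assume that $\omega$ has compact support.

Define $\vec H(z,\xi)$ by $\vec H(z,\xi)\cdot v=-d\omega_z(v\wedge\xi)$, and put $\vec H_T=\vec H(z,\vec T)$. The mass of any current is at least its value on $\omega$, with equality for $T$. Hence
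\begin{equation}\label{e:fv}
\int\dv_SX=T(\iota_Xd\omega)=-\int\vec H_T\cdot X
\end{equation}
for $C^1$ fields $X$ with compact support disjoint from $\spt\partial T$. Take $X=fg_r\,(z-p)$, where $g_r(z)=g((z-p)/r)$ and $g$ is a $C^1$ function supported in $\overline{\bB}_1$. This gives
\begin{equation}\label{e:mon}
r\partial_r\Big(r^{-m}\!\int fg_r\Big)=r^{-m}\!\int\Big(-f\,\nabla g_r\cdot(z-p)^\perp+g_r\,(S\nabla f+f\vec H_T)\cdot(z-p)\Big).
\end{equation}

We use the standard consequences of \eqref{e:mon}; see \cite{Sim}. Mass ratios at interior points are locally bounded above and below, and the density is at least one and upper semicontinuous under convergence. Tangent cones at $p$ exist and are calibrated by $\omega_p$, and the mass measures converge along with the currents. The points of a tangent cone whose density is at least that of the vertex form a linear subspace, the \emph{spine}. Its dimension is at most $m-2$ unless the cone is a multiple of a plane.

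The next result is \cite[Theorem 1.4]{DLSS}, specialized to semicalibrated currents.

\begin{theorem}\label{t:lip}
There are $\beta\in(0,1)$ and $c,C>0$, depending on $m,n,Q$, with the following property. Let $T$ be semicalibrated and compactly supported, and let $r\le1$. Suppose that in $B_{4r}\times\R^n$ it has no boundary and projects to $Q\llbracket B_{4r}\rrbracket$, and that
\[
E:=\|T\|(B_{4r}\times\R^n)/|B_{4r}|-Q<c .
\]
Put $E'=E+r^2\|d\omega\|_\infty^2$. Then there are a $Q$-valued map $f$ on $B_r$ with $\operatorname{Lip}f\le CE^\beta$ and a closed set $G\subset B_r$ over which $T$ is the graph of $f$, such that
\[
|B_r\setminus G|+\Big|\,\|T\|(B_r\times\R^n)-Q|B_r|-\tfrac12\int_{B_r}|Df|^2dx\Big|\le CE^\beta E'r^m .
\]
\end{theorem}

Let $\vec\pi_0$ orient $\R^m\times\{0\}$. Over $G$ we have $|\vec T-\vec\pi_0|\le CE^\beta$. Expanding the area of the graph over $G$ shows that the mass of $T$ over $B_r\setminus G$ is at most $CE^\beta E'r^m$. Therefore
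\begin{equation}\label{e:quartic}
\int_{B_r\times\R^n}|\vec T-\vec\pi_0|^4\le C(E')^{1+\beta}r^m ,
\end{equation}
and this is all that we need from Theorem \ref{t:lip}.

\begin{theorem}\label{t:jones}
Let $d\ge1$ and let $F\subset\R^{m+n}$ be a Borel set.
\begin{enumerate}
\item[(a)] \textup{(Azzam--Tolsa \cite{AT})} Suppose that $\Hc^d(F)<\infty$ and that, for $\Hc^d$-a.e.\ $z\in F$,
\[
\int_0^1\Big(\inf_Lr^{-d-2}\int_{F\cap\bB_r(z)}\dist^2(\cdot,L)\,d\Hc^d\Big)\frac{dr}r<\infty,
\]
where $L$ ranges over affine $d$-planes. Then $F$ is countably $d$-rectifiable.
\item[(b)] \textup{(De Lellis--Fleschler \cite{DLF})} If every closed subset of $F$ of finite $\Hc^d$ measure is countably $d$-rectifiable, then so is $F$.
\end{enumerate}
\end{theorem}

\part{Uniqueness of tangent cones}\label{pt:1}

Let $m\ge3$. In this part the points $p$ range over a fixed closed ball disjoint from $\spt\partial T$, all radii are small, and constants may depend on $T$, $\omega$ and the ball. Set
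\[
\vartheta(p,r)=c_mr^{-m}\int\psi\big(|z-p|^2/r^2\big),\qquad W(p,r)=\vartheta(p,r)-\lfloor\Theta(T,p)\rfloor+Ar,
\]
where $c_m^{-1}=\int_{\R^m}\psi(|x|^2)\,dx$. Then $\vartheta(p,r)\to\Theta(T,p)$ as $r\downarrow0$. By \eqref{e:mon} with $f=1$, the constant $A$ can be chosen so that
\begin{equation}\label{e:W}
r\partial_rW(p,r)\ge r+c\,r^{-m-2}\int_{\bB_{r/2}(p)}|(z-p)^\perp|^2 .
\end{equation}
In particular $W$ is positive and increasing in $r$.

\section{Quantization of the mass ratio}

\begin{proposition}\label{p:quant}
Let $V$ be an $(m-2)$-dimensional subspace, with orthogonal projection $P_V$. Then $\dist(\vartheta(p,r),\Z)\le C\Ac$, where
\[
\Ac=r+r^{-m}\int_{\bB_{3r}(p)}\Big(r^{-2}|(z-p)^\perp|^2+|(\Id-S)P_V|^2\Big).
\]
\end{proposition}

\begin{proof}
Replace $T$ by $T_{p,r}$ and rescale $\omega$ accordingly. Adding a coordinate if necessary, assume that $n$ is even. Orient $V$ and let $dy$ be its volume form. Write $z=(y,w)\in V\times V^\perp$ and $\rho=|w|$. The function $a\ge0$ defined by
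\[
a^2=|z^\perp|^2+|(\Id-S)P_V|^2+|\omega_z-\omega_0|
\]
satisfies $\int_{\bB_3}a^2\le C\Ac$.

\emph{Step 1: a complex structure.} The $2$-form $\sigma=\omega_0(\vec V\wedge\cdot)$ on $V^\perp$ has comass at most one. So $\sigma=\sum\lambda_ie^{2i-1}\wedge e^{2i}$ in some orthonormal basis, with $0\le\lambda_i\le1$. Let $\sigma_J=\sum e^{2i-1}\wedge e^{2i}$ and let $J$ be the associated complex structure. The form $2\sigma-\sigma_J$ also has comass at most one, so $1-\sigma_J\le2(1-\sigma)$ on unit simple $2$-vectors.

A tangent plane of $T$ meets $V^\perp$ in dimension at least two. Write $\vec T=\xi\wedge u\wedge u'$, with $u,u'\in V^\perp$ orthonormal and $\xi$ orthogonal to them. Since $S$ maps $V$ into the plane of $\xi$, we can choose the orientations so that $|\xi-\vec V|\le Ca$. On the Grassmannian, $\omega_z$ attains its maximum at $\vec T$. Hence $\omega_z(\vec V\wedge u\wedge u')\ge1-Ca^2$, and
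\[
\tfrac12|u'-Ju|^2=1-\sigma_J(u\wedge u')\le Ca^2 .
\]
As $(dy\wedge\sigma_J)(\vec T)=\langle\xi,\vec V\rangle\,\sigma_J(u\wedge u')$, we obtain
\begin{equation}\label{e:kahler}
|1-(dy\wedge\sigma_J)(\vec T)|\le Ca^2 .
\end{equation}
Moreover the tangent plane is within $Ca$ of $V\oplus\C u$, so $\dist(w,\C u)\le|z^\perp|+Ca\le Ca$. The angle between the complex lines $\C u$ and $\C w$ is thus at most $Ca/\rho$. Consequently
\begin{equation}\label{e:line}
\dist(v,V\oplus\C w)\le Ca/\rho\qquad\text{for every unit vector $v$ tangent to $T$.}
\end{equation}

\emph{Step 2: winding numbers.} Let $\eta=\rho^{-2}\langle Jw,dw\rangle$. Then $d(\rho^2\eta)=2\sigma_J$, and $d\eta$ is $2\rho^{-2}\sigma_J$ composed with the projection onto $(V\oplus\C w)^\perp$. By \eqref{e:line}, $d\eta$ has norm at most $Ca^2\rho^{-4}$ on the tangent plane of $T$.

For almost every $(y,\rho)$ in $O=\{|y|<1,\ 0<\rho<2\}$, the slice $\Gamma_{y,\rho}$ of $T$ by the map $z\mapsto(y,\rho)$ is an integral $1$-cycle. Put $g(y,\rho)=\Gamma_{y,\rho}(\eta)/2\pi$. Given $\Phi\in C^1_c(O;\R^{m-1})$, let $\varpi=\iota_\Phi(dy\wedge d\rho)$. Since $T(d(\varpi\wedge\eta))=0$,
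\[
2\pi\Big|\int_Og\dv\Phi\,dy\,d\rho\Big|=|T(\varpi\wedge d\eta)|\le C\int|\Phi|\,a^2\rho^{-4}.
\]
Thus $g\in BV_{\rm loc}(O)$ and $\int_O\rho^4\,d|Dg|\le C\Ac$.

Let $\bar g$ be the mean of $g$ over $O'=O\cap\{\rho>1\}$. The Poincar\'e inequality gives $\int_{O'}|g-\bar g|\le C\Ac$. For almost all $y$ and $\rho<1<\rho'$, the difference $|g(y,\rho)-g(y,\rho')|$ is at most the variation of $g(y,\cdot)$ on $(\rho,2)$. Multiplying by $\rho^3$ and integrating, we conclude that
\begin{equation}\label{e:poinc}
\int_O\rho^3|g-\bar g|\,dy\,d\rho\le C\Ac .
\end{equation}

\emph{Step 3: the mass ratio is close to $\bar g$.} Let $f=c_m\psi(|y|^2+\rho^2)$. By \eqref{e:kahler} and the identity $T(dy\wedge d(f\rho^2\eta))=0$,
\[
\vartheta(p,r)=T(f\,dy\wedge\sigma_J)+O(\Ac)=\int_Og\,(-\pi\rho^2\partial_\rho f)\,dy\,d\rho+O(\Ac).
\]
The weight $-\pi\rho^2\partial_\rho f$ lies between $0$ and $C\rho^3$, and its integral is $\int2\pi\rho f\,dy\,d\rho=1$. Hence $|\vartheta(p,r)-\bar g|\le C\Ac$ by \eqref{e:poinc}.

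\emph{Step 4: $\bar g$ is close to an integer.} By the coarea formula and Chebyshev's inequality, there is $(y,\rho)\in O'$ whose slice $\Gamma$ satisfies
\[
\mathbf M(\Gamma)\le C,\qquad\int a^2\,d\|\Gamma\|\le C\Ac,\qquad|g(y,\rho)-\bar g|\le C\Ac .
\]
Decompose $\Gamma$ into closed Lipschitz curves $\gamma_i$ in $V^\perp\setminus\{0\}$ with additive mass \cite[4.2.25]{Fed}. Let $l_i$ be the length of the image of $\gamma_i$ in the complex projective space of $V^\perp$. By \eqref{e:line}, $\sum l_i\le C\int a\,d\|\Gamma\|\le C\Ac^{1/2}$.

We claim that $\dist(\int_{\gamma_i}\eta,2\pi\Z)\le Cl_i^2$. This is trivial unless $l_i$ is small. In that case take a point $e$ of $\gamma_i$. The form $\eta-d\arg\langle w,e\rangle_\C$ descends to a smooth form on a neighborhood of $[e]$ in projective space, and it vanishes at $[e]$. Its integral over $\gamma_i$ is therefore $O(l_i^2)$, while that of $d\arg\langle w,e\rangle_\C$ lies in $2\pi\Z$. This proves the claim. Summing over $i$ gives $\dist(g(y,\rho),\Z)\le C\Ac$.
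\end{proof}

\section{Proof of Theorem \ref{t:unique}}

For $L\in\mathbb N$, let $X_L$ be the set of points of $\spt T$ in our ball such that $W(p,r)\le1-1/L$ for all small $r\le 1/L$. Every point of $\spt T$ in the ball belongs to some $X_L$. Given $\eps>0$, call $p$ \emph{slow} at scale $r$ if $W(p,20r)\le(1+\eps)W(p,r)$.

\begin{lemma}\label{l:slow}
For each $L$ and $\lambda>0$ there is $\eps>0$ with the following property. If $r$ is small, the points of $X_L$ in any ball of radius $r$ that are slow at scale $r$ lie within distance $\lambda r$ of an affine $(m-3)$-plane.
\end{lemma}

\begin{proof}
Otherwise there are such points $p_0,\dots,p_{m-2}$, each at distance at least $\lambda r$ from the affine span of the preceding ones. Let $V$ be spanned by the vectors $p_i-p_0$. Then
\[
|(\Id-S)P_V|^2\le C(\lambda)r^{-2}\sum_i|(z-p_i)^\perp|^2 .
\]
We have $W(p_j,r)\le L\dist(W(p_j,r),\Z)$ and $\bB_{3r}(p_j)\subset\bB_{5r}(p_i)$. So Proposition \ref{p:quant} and \eqref{e:W} give, for each $j$,
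\[
W(p_j,r)\le C(\lambda,L)\sum_i\big(W(p_i,20r)-W(p_i,r)\big)\le C(\lambda,L)\,\eps\sum_iW(p_i,r).
\]
Sum over $j$. For small $\eps$ this contradicts $W>0$.
\end{proof}

Fix $L$ and $s>m-3$. Choose $\delta>0$ with $m-3+(m+n)\delta<s$. Let $\lambda\le\frac1{20}$, and take $\eps$ from Lemma \ref{l:slow}. A ball of radius $\lambda^j$ is covered by $C_0\lambda^{-m-n}$ balls of radius $\lambda^{j+1}$, where $C_0=C_0(m,n)$. For $j\ge j_0$, with $j_0$ large, its slow points in $X_L$ are covered by $C_0\lambda^{3-m}$ such balls.

Let $Y_k$ be the set of $p\in X_L$ that fail to be slow at no more than $\delta k$ of the scales $\lambda^{j_0},\dots,\lambda^{k-1}$. There are at most $2^k$ possibilities for the set of these exceptional scales. For each of them we refine the cover scale by scale. This covers $Y_k$ by at most
\[
C(2C_0)^k\lambda^{-(m-3+(m+n)\delta)k}
\]
balls of radius $\lambda^k$. If $\lambda$ is small, the sum of the $s$-th powers of the radii is summable in $k$. Thus $\Hc^s$-almost every $p\in X_L$ lies in only finitely many $Y_k$. For such $p$ we have $W(p,\lambda^k)\le C(1+\eps)^{-\delta k}$.

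Since $L$ and $s$ were arbitrary, every $p$ outside a set of dimension at most $m-3$ satisfies $W(p,r)\le Cr^{2a}$ for some $C$ and $a\in(0,1)$. In particular $\Theta(T,p)$ is an integer. By \eqref{e:mon}, \eqref{e:W} and Cauchy--Schwarz,
\[
\big|r\partial_r\|T_{p,r}\|(g)\big|\le C\|g\|_{C^1}\big(W(p,4r)^{1/2}+r\big)\le C\|g\|_{C^1}r^a .
\]
Integrating in $r$ shows that all tangent cones at $p$ have the same mass measure, and gives \eqref{e:rate}. Their orientation is determined by $\omega_p$, so they coincide. \qed

\part{Rectifiability of flat singular points}\label{pt:2}

\section{Main result and reduction}

Let $\mathfrak F$ be the set of $p\in\Sing(T)$ at which the tangent cone is unique, has the form $Q\llbracket\pi\rrbracket$ for a plane $\pi$, and
\begin{equation}\label{e:flat}
\dist(z,p+\pi)=O(|z-p|^{1+\alpha})\quad\text{on }\spt T,\qquad\text{for some }\alpha>0 .
\end{equation}

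\begin{theorem}\label{t:flat}
If $m\ge3$ and $\omega\in C^{2,\kappa}$, then $\mathfrak F$ is countably $(m-2)$-rectifiable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}, given Theorem \ref{t:flat}]
Let $m\ge3$. The exceptional set of Theorem \ref{t:unique} is $\Hc^{m-2}$-null, which settles uniqueness. Let $p$ be a singular point outside it.

Suppose that $T_p=Q\llbracket\pi\rrbracket$. Apply \eqref{e:rate} to a cutoff of $\dist^2(\cdot,\pi)$. By the lower bound on mass ratios, $\dist^{m+2}(\cdot,\pi)\le Cr^a$ on $\spt T_{p,r}\cap\bB_{1/4}$. Hence $p\in\mathfrak F$.

Consider the remaining points, and among them the set $E_Q$ of those with density $Q$. If $p_j\to p$ in $E_Q$, every limit of $(p_j-p)/|p_j-p|$ lies in the spine of $T_p$, by upper semicontinuity of the density. The spine has dimension at most $m-2$. By the cone criterion \cite[3.3.5]{Fed}, $E_Q$ is countably $(m-2)$-rectifiable.

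If $m=2$, apply the case $m=3$ to $T\times\llbracket(0,1)\rrbracket$, which is semicalibrated by $\omega\wedge dt$. Its singular set $\Sing(T)\times(0,1)$ has $\sigma$-finite length, so $\Sing(T)$ is countable. Its tangent cones are products, so uniqueness almost everywhere gives uniqueness at every point of $\Sing(T)$.
\end{proof}

\subsection{Normalization}
Let $p\in\mathfrak F$. Choose coordinates $z=(x,y)\in\R^m\times\R^n$, from a fixed finite list, in which $\pi$ has small slope. Replace $T$ by the restriction of $T_{p,10^{-k}}$, with $k$ large, to a ball of generic radius in $(5,6)$. We arrive at the following situation, with $\bar\mu$ as small as we wish.

\begin{assumption}\label{a:flat}
We have $0\in\Sing(T)$ and $\alpha\in(0,1)$. In $B_4\times\R^n$ the current has no boundary, projects to $Q\llbracket B_4\rrbracket$, and has mass ratios at most $C(m,Q)$. The plane $\pi$ is the graph of a linear map $\ell$ with $|\ell|\le\eps_0/2$, and $\omega_0(\vec\pi)=1$. Finally,
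\[
\|D\omega\|_{C^{1,\kappa}}\le\bar\mu,\qquad|y-\ell(x)|\le\bar\mu|x|^{1+\alpha}\quad\text{on }\spt T\cap(B_4\times\R^n).
\]
\end{assumption}

For $r\le1$, the current $T_{0,r}$ satisfies the same assumption with $\bar\mu r^\alpha$ in place of $\bar\mu$. Unless stated otherwise, constants now depend only on $m,n,Q,\kappa$, and $\eps_0$ is a small constant of this kind. Let $\beta$ be an exponent valid in Theorem \ref{t:lip} for all multiplicities allowed by the mass ratio bound, and put
\[
\gamma=\min\{\beta^2/4,\ \kappa^2/(8m+24)\}.
\]
We will use parameters $0<\eps\le\eps_0$ and $0<h\le\eps^\Lambda$. The exponent $\Lambda$ is chosen last, so large that $\eps^{-C}h^c\le1$ for each of the finitely many pairs of constants $C,c$ that occur below. These constants do not depend on $\Lambda$.

The \emph{average} $\bar u\in L^1(B_4;\R^n)$ is the barycenter of the vertical slices of $T$. That is, $Q\int\bar u\cdot\zeta\,dx=T(y\cdot\zeta(x)\,dx)$ for all test maps $\zeta$.

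\subsection{Reference surfaces}
A \emph{reference surface} is the graph $M$ of a map $\varphi\in C^3(\R^m;\R^n)$ with
\[
\|D\varphi\|_\infty\le\eps_0,\qquad\mu:=\|D\omega\|_{C^{1,\kappa}}+\|D^2\varphi\|_\infty+\|D^3\varphi\|_\infty\le\eps_0 .
\]
Let $o=(0,\varphi(0))$, let $\rho$ be the Euclidean distance from $o$ restricted to $M$, and set
\[
U_s=\{x:\rho(x,\varphi(x))<s\},\qquad\bC_s=U_s\times\R^n .
\]
For $\frac14\le s\le2$, the domain $U_s$ is a small $C^3$ perturbation of $B_s$. The \emph{height} of $M$ over a set $U$ is the supremum of $|y-\varphi(x)|$ on $\spt T\cap(U\times\R^n)$. It bounds $\|\bar u-\varphi\|_{L^1(U)}$ up to a constant.

The mean curvature $\vec H_M$ equals $\vec H(\cdot,\vec M)$ exactly where
\[
\Pc\varphi:=-\dv a(D\varphi)+b(x,\varphi,D\varphi)=0 .
\]
Here $a$ is the derivative of the area integrand, and $b$ is the vertical part of $\vec H$ times the area integrand. The $C^{1,\kappa}$ norm of $b$ is $O(\mu)$. Let $\Lc$ be the linearization of $\Pc$ at $\varphi$. Since $\eps_0$ is small, $\Pc$ and $\Lc$ are small perturbations of $-\Delta$. Schauder and $W^{2,p}$ estimates for the Laplacian \cite{GT} and the contraction principle give the following facts, for $U=U_s$ or $U=B_4$.
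\begin{itemize}
\item[(E1)] If $d=\|g\|_{C^{2,\kappa}(U)}+\|\Pc\varphi\|_{C^{0,\kappa}(U)}$ is small, there is $v$ with $\Pc(\varphi+v)=0$ in $U$, $v=g$ on $\partial U$, and $\|v\|_{C^{2,\kappa}}\le Cd$.
\item[(E2)] For bounded $f$, the problem $\Lc^*\zeta=f$, $\zeta|_{\partial U}=0$ has a solution with $\|\zeta\|_{C^1}\le C\|f\|_\infty$.
\item[(E3)] At distance $t\le1$ from the boundary of any bounded domain, solutions of $\Pc\varphi=0$ with bounded $C^{2,\kappa}$ norm and small slope have $C^{3,\kappa}$ norm at most $Ct^{-2}$. Two reference surfaces that solve the equation satisfy $\|\varphi-\varphi^*\|_{C^2}\le Ct^{-m-2}\|\varphi-\varphi^*\|_{L^1}$ there.
\end{itemize}
Apply (E1) to $\ell$ on $B_4$ with $g=0$, use interior Schauder estimates, and cut off. We obtain a reference surface, called \emph{planar}, with $\|\varphi-\ell\|_{C^3}\le C\bar\mu$. It solves the equation and has height at most $C\bar\mu$ over $B_3$.

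\section{Height, tilt and average estimates}

We say that $M$ is \emph{$(s,h)$-adapted} if $\Pc\varphi=0$ in $U_s$ and the height of $M$ over $U_s$ is at most $h$. In this section and the next, $M$ is $(s,h)$-adapted with $\frac12\le s\le2$ and $h\le\eps^\Lambda$, and we work in $\bC_{s-\eps/8}$.

Let $\bp$ be the nearest point projection onto $M$, and extend objects on $M$ by composition with $\bp$. Let $P$ be the projection onto the tangent plane of $M$, let $A$ be its second fundamental form, and let $A_v$ be the shape operator of a normal vector $v$. Put
\[
N=z-\bp(z),\qquad\theta=|\vec T-\vec M|,\qquad e=\tr(SP^\perp),\qquad K=P^\perp S\,D\bp .
\]
The tensor $K$ plays the role of the derivative of $N$ along $T$. On $\spt T$, $|N|$ is within a factor $2$ of $|y-\varphi(x)|$. Since $\omega_z(\vec T)=1$ and $\omega_z(\vec M)\ge0$, the orientation $\vec T$ stays away from $-\vec M$. Hence $e$ and $\theta^2$ are comparable. The formula $D\bp=(\Id-A_N)^{-1}P$ and the principal angles between the two planes give
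\begin{equation}\label{e:angles}
\begin{gathered}
K^*K=P(\Id-S)P+O(\theta^4+|N|\theta^2),\qquad|K|^2=e+O(\theta^4+|N|\theta^2),\\
\langle\vec T,\vec M\rangle=1-\tfrac12e+O(\theta^4).
\end{gathered}
\end{equation}

We also have $\dv_SN=e-\vec H_M\cdot N+O(\mu|N|(\theta+|N|))$. The equation for $M$ gives $\vec H_T-\vec H_M=O(\mu(\theta+|N|))$. Thus $\tilde e:=\dv_SN+\vec H_T\cdot N$ satisfies
\begin{equation}\label{e:outer}
\tilde e=e+O\big(\mu|N|(\theta+|N|)\big),\qquad\int\big(f\tilde e+N\cdot S\nabla f\big)=0
\end{equation}
for every test function $f$, by \eqref{e:fv} with $X=fN$.

\begin{lemma}\label{l:tilt}
If $z\in\spt T$ and $\bB_{2t}(z)\subset\bC_{s-\eps/8}$, then
\begin{equation}\label{e:local}
|N(z)|^2+t^{2-m}\int_{\bB_t(z)}\theta^2\le Ct^{-m}\int_{\bB_{2t}(z)}|N|^2 .
\end{equation}
Moreover,
\begin{equation}\label{e:global}
\int_{\bC_{s-\eps/3}}\theta^2\le C\eps^{-2}h^2,\qquad\int_{\bC_{s-\eps/2}}\theta^4\le h^{2+\gamma}.
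\end{equation}
\end{lemma}

\begin{proof}
We have $\tilde e\ge e/2-C|N|^2$ and $|SN|\le e^{1/2}|N|$. Taking for $f$ the square of a cutoff in \eqref{e:outer} gives the tilt bound in \eqref{e:local}. A covering then gives the first bound in \eqref{e:global}.

Next use \eqref{e:mon} centered at $z$, with $f=|N|^2$ and $g=\psi(|\cdot|^2)$. The first term on its right side is nonnegative. The field $g_r\,(\cdot-z)$ equals $-\nabla\Gamma$ for a function with $0\le\Gamma\le r^2g_r$. So \eqref{e:outer} shows that the term containing $\nabla f=2N$ is
\[
2r^{-m}\int\Gamma\tilde e\ge-Cr^{2-m}\int g_r|N|^2 .
\]
Thus $\exp(Cr)\,r^{-m}\int g_r|N|^2$ is nondecreasing in $r$, which completes \eqref{e:local}.

For the last bound let $t=h^{1-\beta/4}$ and $z\in\spt T\cap\bC_{s-\eps/2}$. By \eqref{e:local},
\[
E_z:=t^{-m}\int_{\bB_{6t}(z)}\theta^2\le Ch^2/t^2=Ch^{\beta/2}.
\]
In $\bB_{6t}(z)$ the support lies within $C(h+t^2)\ll t$ of the plane through $z$ parallel to $T_{\bp(z)}M$. Restrict $T$ to a concentric ball of generic radius in $(5t,6t)$. In the cylinder of radius $4t$ over that plane, the restriction has no boundary and projects to an integer multiple of the disk. Its excess is at most $C(E_z+t^2)$. By the bounds on mass ratios, the integer is positive and bounded. Hence \eqref{e:quartic} gives
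\[
\int_{\bB_t(z)}\theta^4\le Ct^m\big(E_z^{1+\beta}+t^{2+2\beta}\big)\le Ch^{\beta^2/2}\int_{\bB_{6t}(z)}\theta^2+Ct^mh^{2+\beta}.
\]
Sum over a cover by at most $Ct^{-m}$ such balls, with bounded overlap. The total is at most $C\eps^{-2}h^{2+\beta^2/2}\le h^{2+\gamma}$.
\end{proof}

The next lemma takes the place of the center manifold. Primes denote objects attached to $M'$.

\begin{lemma}\label{l:refit}
There is a graph $M'$ with $\Pc\varphi'=0$ in $U'_{s-\eps}\subset U_s$ and
\[
\|\varphi'-\varphi\|_{C^3(\R^m)}\le h^\gamma,\qquad\|\bar u-\varphi'\|_{L^1(U'_{s-\eps})}\le h^{1+\gamma}.
\]
\end{lemma}

\begin{proof}
Let $w=\bar u-\varphi$. Let $\Pi_i$ be the $\R^n$-valued $m$-form obtained from $dx$ by replacing $dx^i$ with $d(y-\varphi(x))$. Since $\partial T=0$, for test functions $f$ we have
\[
T(f\,dx)=Q\int f\,dx,\quad T(f\,(y-\varphi)\,dx)=Q\int fw\,dx,\quad T(f\,\Pi_i)=Q\langle\partial_iw,f\rangle .
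\]
As $|\Pi(\vec T)|\le C(\theta+|N|)$, it follows that $\|w\|_{BV(U_{s-\eps/2})}\le Ch/\eps$.

Take $X=(0,\zeta(x))$ in \eqref{e:fv}, with $\zeta\in C^1_c(U_{s-\eps/2})$. Where $\theta$ is small, the tangent plane is the graph of a matrix $B$, and $\Pi(\vec T)=(B-D\varphi)\,dx(\vec T)$. There
\[
\dv_SX+\vec H_T\cdot X=\big(a(B):D\zeta+b(x,y,B)\cdot\zeta\big)\,dx(\vec T).
\]
Expand to first order about $(y,B)=(\varphi,D\varphi)$. The resulting expression is linear in $\vec T$. It differs from the left side by $O(\|\zeta\|_{C^1}(\theta^2+|N|^{1+\kappa}))$, and this bound is trivial where $\theta$ is not small. The terms of order zero integrate to zero, because $\Pc\varphi=0$. The terms of order one integrate to $Q\langle\Lc w,\zeta\rangle$. Hence
\begin{equation}\label{e:Lw}
|\langle\Lc w,\zeta\rangle|\le C\eps^{-2}h^{1+\kappa}\|\zeta\|_{C^1}.
\end{equation}

Let $w_\tau$ be the mollification of $w$ at scale $\tau=h^{\kappa/(4m+12)}\ll\eps$, and let $U=U_{s-2\eps/3}$. On $U$,
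\[
\|w_\tau\|_{C^3}\le Ch^{1-\kappa/4},\qquad\|w-w_\tau\|_{L^1}\le C\tau h/\eps .
\]
Let $\zeta\in C^1(\overline U)$ vanish on $\partial U$, and extend it by zero. The coefficients of the weak form of $\Lc$ are of class $C^{0,\kappa}$. So $\langle\Lc w_\tau,\zeta\rangle$ and $\langle\Lc w,\zeta_\tau\rangle$ differ by at most $C\tau^\kappa\|w\|_{BV}\|\zeta\|_{C^1}$. With \eqref{e:Lw},
\[
|\langle\Lc w_\tau,\zeta\rangle|\le\eps^{-C}h^{1+2\gamma}\|\zeta\|_{C^1(U)}.
\]

By (E1) with $g=w_\tau$, we find $v$ with $\Pc(\varphi+v)=0$ in $U$ and $\|v\|_{C^{2,\kappa}}\le Ch^{1-\kappa/4}$. Then $\|\Lc v\|_\infty\le C\|v\|_{C^2}^{1+\kappa}\le Ch^{1+\kappa/2}$. Since $v-w_\tau$ vanishes on $\partial U$, duality with (E2) gives $\|v-w_\tau\|_{L^1(U)}\le\eps^{-C}h^{1+2\gamma}$. Therefore $\|w-v\|_{L^1(U)}\le h^{1+\gamma}$.

By (E3) and interpolation between $C^2$ and $C^{3,\kappa}$, we have $\|v\|_{C^3}\le\eps^{-C}h^{\kappa/4}$ on $U_{s-3\eps/4}$. Multiply $v$ by a cutoff supported there and equal to one on $U_{s-5\eps/6}$. Adding the result to $\varphi$ gives $\varphi'$.
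\end{proof}

\section{The frequency function}

Write $\Ec=h^{2+\gamma}$. Applied to fields on $M$, the symbols $\nabla$ and $\dv$ are intrinsic.

\begin{lemma}\label{l:var}
Let $f$ be a $C^1$ function and $V$ a $C^1$ tangent field on $M$, both supported in $\{\rho\le s-\eps\}$. Then
\begin{align}
\int\big(f\tilde e+N\cdot K\nabla f\big)&=0,\label{e:O}\\
\int\big(|N|^2\dv V+2N\cdot KV\big)&=O\Big(\mu\int|V||N|^2+\Ec\|V\|_{C^1}\Big),\label{e:H}\\
\int\big(|K|^2\dv V-2K^*K:\nabla V\big)&=O\Big(\mu\int\big(|V|\theta^2+(|V|+|\nabla V|)|N|^2\big)+\Ec\|V\|_{C^1}\Big).\label{e:I}
\end{align}
\end{lemma}

\begin{proof}
Identity \eqref{e:O} is \eqref{e:outer} for $f\circ\bp$. For \eqref{e:H}, use $X=|N|^2V$ in \eqref{e:fv}. The error other than the mean curvature term is $O(\|V\|_{C^1}|N|^2(\theta+|N|))$, which is controlled by \eqref{e:global}.

For \eqref{e:I}, let $X=(\Id-A_N)V$. This is the velocity of $z$ when $\bp(z)$ moves with velocity $V$ and $N$ is parallel in the normal bundle. We write $\simeq$ for equality up to
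\[
O\big(\mu|V|(\theta^2+|N|^2)+|\nabla V|(\mu|N|^2+|N|\theta^2+\theta^4)\big).
\]
By \eqref{e:global}, the integral of such a term is an admissible error. For tangent $v$ and normal $v'$,
\[
DX[(\Id-A_N)v]=(\Id-A_N)\nabla_vV-(\nabla_vA)_NV+A(v,X),\qquad DX[v']=-A_{v'}V .
\]
Up to $O(\mu|V||N|)$, the two off-diagonal blocks of $DX$ form a skew-symmetric map. The projection $S$ is symmetric and its off-diagonal blocks are $O(\theta)$, so these blocks contribute $\simeq0$ to $\dv_SX$. By the Codazzi equation, the trace of the tangential block is $\simeq\dv V-\nabla^\perp_V\vec H_M\cdot N$. With \eqref{e:angles} we obtain
\begin{equation}\label{e:divX}
\dv_SX\simeq\dv V-\nabla_V^\perp\vec H_M\cdot N-K^*K:\nabla V .
\end{equation}

To cancel the term linear in $N$, set $\mathsf v=\bp^*\mathrm{vol}_M$ and $\tilde\omega=(1-\vec H_M\cdot N)\,\mathsf v$. Then $d\tilde\omega=-\vec H_M^\flat\wedge\mathsf v$. Since $D\bp\,X=V$, the Lie derivative of $\tilde\omega$ is
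\[
L_X\tilde\omega=\big((1-\vec H_M\cdot N)\dv V-\nabla^\perp_V\vec H_M\cdot N\big)\mathsf v .
\]
Also $\mathsf v(\vec T)=\langle\vec T,\vec M\rangle/\det(\Id-A_N)$ and $\det(\Id-A_N)=1-\vec H_M\cdot N+O(\mu|N|^2)$. Thus
\begin{equation}\label{e:lie}
L_X\tilde\omega(\vec T)\simeq\big(1-\tfrac12|K|^2\big)\dv V-\nabla_V^\perp\vec H_M\cdot N .
\end{equation}

By \eqref{e:fv} and $\partial T=0$, the difference of the left sides of \eqref{e:divX} and \eqref{e:lie} has the same integral as $\Xi(X\wedge\vec T)$, where $\Xi=d\omega-d\tilde\omega$. The form $\Xi$ and its Lipschitz constant are $O(\mu)$. The equation for $M$ says that $\Xi(v\wedge\vec M)=0$ at points of $M$, for every vector $v$. Finally $X\wedge\vec T=X^\perp\wedge\vec T$ and $|X^\perp|\le C\theta|V|$. Hence $\Xi(X\wedge\vec T)\simeq0$, and \eqref{e:I} follows.
\end{proof}

On $M$ define
\[
Z=\rho\nabla\rho,\qquad\nu=|\nabla\rho|^2,\qquad Y=Z/\nu .
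\]
Since $Z=P(\cdot-o)$ and $\nu=1-|P^\perp(\cdot-o)|^2/\rho^2$, these objects are $C^1$. On $\{\rho\le2\}$ they satisfy
\[
|\nu-1|+|\nabla Z-\Id|+|\nabla Y-\Id|\le C\mu .
\]
For $\frac1{100}\le r\le s-\eps$ let $\phi=\psi(\rho^2/r^2)$ and $\chi=-2r^{-2}\psi'(\rho^2/r^2)$. Then $0\le\phi\le C\chi$ and
\[
\nabla\phi=-\chi Z,\qquad r\partial_r\phi=\rho^2\chi,\qquad Z\cdot\nabla\chi=-\nu(r\partial_r\chi+2\chi).
\]
We set
\[
\bH(r)=\int\chi\nu|N|^2,\qquad\bF(r)=\int\chi\nu\,N\cdot KY .
\]
Where $\bH>0$, the \emph{frequency} and its \emph{defect} are
\[
\bI=\frac{\bF}{\bH},\qquad\bR=\frac1{\bH}\int\chi\nu\,|KY-\bI N|^2 .
\]
Under $z\mapsto z/q$, the values $\bH(q)$ and $\bF(q)$ become $q^m\bH(1)$ and $q^m\bF(1)$.

\begin{proposition}\label{p:freq}
We have $\bI\ge-1$. At every radius where $\bH(r)\ge h^{2+3\gamma/4}$,
\begin{align}
r\partial_r\log(r^{-m}\bH)&=2(\bI-1)+O(\mu+h^{\gamma/4}),\label{e:logH}\\
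r\partial_r\log(2+\bI)&\ge\frac{\bR}{2+\bI}-C(\mu+h^{\gamma/4}).\label{e:logI}
\end{align}
\end{proposition}

\begin{proof}
Let $\bD=\int\phi e$ and $\bG=\int\chi\nu|KY|^2$. By \eqref{e:O}, $\bF=\int\phi\tilde e$. So \eqref{e:outer} gives $|\bF-\bD|\le C\mu(\bD+\bH)$. In particular $\bI\ge-1$ and $\bD\le C(|\bF|+\bH)$.

Use $V=\chi Z$ in \eqref{e:H} and $V=\phi Y$ in \eqref{e:I}. By \eqref{e:angles} and \eqref{e:global}, we may exchange $e$ and $|K|^2$ at the cost $O(\Ec)$. We obtain
\begin{align*}
r\partial_r\bH&=(m-2)\bH+2\bF+O(\mu\bH+\Ec),\\
r\partial_r\bD&=(m-2)\bD+2\bG+O(\mu(\bD+\bH)+\Ec).
\end{align*}
The first line gives \eqref{e:logH}. By \eqref{e:outer} and Cauchy--Schwarz,
\[
|r\partial_r\bF-r\partial_r\bD|=\Big|\int\rho^2\chi(\tilde e-e)\Big|\le C\mu\big((\bH\,r\partial_r\bD)^{1/2}+\bH\big).
\]
Therefore
\[
r\partial_r\bF=(m-2)\bF+2\bG+O\big(\mu(\bH+|\bF|+(\bH\bG)^{1/2})+\Ec\big).
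\]
Now $\bG/\bH=\bI^2+\bR$, so $(\bG/\bH)^{1/2}\le1+|\bI|+\bR$. It follows that
\[
r\partial_r\bI=2\bR+O\big(\mu\bR+(2+\bI)(\mu+\Ec/\bH)\big),
\]
which implies \eqref{e:logI}.
\end{proof}

We also record how these quantities depend on $M$. Suppose that two reference surfaces satisfy $\|\varphi-\varphi'\|_{C^2}\le d$ on a domain. The formulas above and the $C^3$ bounds show that
\begin{equation}\label{e:stable}
|N-N'|+|K-K'|\le Cd
\end{equation}
at points of $\spt T$ whose two nearest points lie over that domain, together with the segment joining their base points. If the domain contains $U_{r+\eps}$ and $d\le h$, then $\chi$, $\nu$ and $Y$ also change by at most $Cd$. Since $|N|\le h$ and $\int|K|\le Ch/\eps$, in that case
\begin{equation}\label{e:jump}
|\bH(r)-\bH'(r)|+|\bF(r)-\bF'(r)|\le Chd/\eps .
\end{equation}

\section{Iteration across scales}

\begin{definition}
A pair $(M,h)$ with $h\le\eps^\Lambda$ is an \emph{$\eps$-fit} for $T$ if $M$ is $(1+\eps,h)$-adapted and
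\[
\|\bar u-\varphi\|_{L^1(U_{1+\eps})}\le h^{1+\gamma},\qquad\bH(1)\ge h^{2+\gamma/2}.
\]
\end{definition}

Thus the average of the sheets is much closer to $M$ than the sheets themselves are. We show that a singular point admits a first fit, that each fit produces the next, and that the height of a fit is nearly optimal.

\begin{lemma}\label{l:start}
Let $\Lambda'\ge\Lambda$, and let $\eps_1>0$ be small. If $\bar\mu$ is small enough, there are $\eps\le\eps_1$, $r_0\in[\frac12,1]$ and an $\eps$-fit $(M,h)$ for $T_{0,r_0}$ with
\[
h\le\eps^{\Lambda'},\qquad\bI(1)\le1/\eps,\qquad\|D\varphi-\ell\|_\infty+\mu\le C\eps_1 .
\]
\end{lemma}

\begin{proof}
Fix a small $\delta>0$, depending on $\Lambda'$. Call $(M,s,h)$ admissible if $M$ is $(s,h)$-adapted and
\[
\tfrac12+h^\delta\le s\le1,\qquad\|\varphi-\ell\|_{C^3}+h^{\gamma/2}\le\eps_1 .
\]
The planar surface gives an admissible triple with $h=C\bar\mu$. Let $h_*$ be the infimum of $h$ over admissible triples. If $h_*=0$, a $C^2$ limit of the surfaces contains $\spt T$ near $0$. The constancy theorem then makes $0$ a regular point. Hence $h_*>0$, and we choose an admissible triple with $h<2h_*$.

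Apply Lemma \ref{l:refit} with $t=h^{2\delta}$ in place of $\eps$. For small $\bar\mu$,
\[
h^\delta-5t\ge(h/2)^\delta,\qquad h^{\gamma/2}-h^\gamma\ge(h/2)^{\gamma/2}.
\]
So $(M',s-5t,h/2)$ meets every requirement for admissibility except possibly the height bound. As $h/2<h_*$, that bound fails: the height of $M'$ over $U'_{s-5t}$ exceeds $h/2$.

On the other hand $\|\varphi-\varphi'\|_{L^1(U'_{s-t})}\le Ch$, so $M'$ is $(s-2t,t^{-C}h)$-adapted by (E3). Put $r_0=s-3t$. Since $\chi'\ge ct^2$ over $U'_{s-4t}$, Lemma \ref{l:tilt} gives
\[
\bH'(r_0)\ge t^Ch^2,\qquad|\bF'(r_0)|\le t^{-C}h^2 .
\]
Let $\eps=t^{C_1}$, with $C_1$ larger than twice these exponents plus one, and rescale $M'$ by $r_0$. This surface, with $h/\eps$ as its height bound, is the required fit, provided that $2\delta C_1(\Lambda'+1)\le1$.
\end{proof}

\begin{lemma}\label{l:step}
Let $(M,h)$ be an $\eps$-fit with $h\le\eps^{2\Lambda}$ and $\|D\varphi\|_\infty,\mu\le\frac34\eps_0$. Suppose that
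\[
\tfrac1{100}\le q\le1-10\eps,\qquad q^{-\bI(1)}\le1/\eps .
\]
Then $\bH\ge\eps^C\bH(1)$ on $[q,1]$, and \eqref{e:logH}, \eqref{e:logI} hold there. Moreover $T_{0,q}$ has an $\eps$-fit $(M',h')$ with $qU'_{1+\eps}\subset U_{1+\eps}$ and
\begin{gather*}
\mu'\le q\mu+h^{\gamma/2},\qquad\|D\varphi'\|_\infty\le\|D\varphi\|_\infty+h^{\gamma/2},\\
\Big|\log\frac{2+\bI'(1)}{2+\bI(q)}\Big|+\Big|\log\frac{\bH'(1)}{q^{-m}\bH(q)}\Big|\le h^{\gamma/4}.
\end{gather*}
\end{lemma}

\begin{proof}
Consider an interval $[r,1]\subset[q,1]$ on which $\bH\ge h^{2+3\gamma/4}$. There \eqref{e:logI} gives $2+\bI\le2(2+\bI(1))$. Then \eqref{e:logH} gives $\bH\ge c\eps^4\bH(1)\ge2h^{2+3\gamma/4}$. By continuity we can take $r=q$, which proves the first assertion.

Put $\tilde h=\eps^{-m-2}\bH(1)^{1/2}$, so that $h^{1+\gamma/4}\le\tilde h\le\eps^{-C}h$. By \eqref{e:local}, $M$ is $(1-2\eps,\tilde h)$-adapted. Apply Lemma \ref{l:refit} with these parameters, and call the result $M''$. Both $\varphi$ and $\varphi''$ are within $\eps^{-C}h^{1+\gamma}$ of $\bar u$ in $L^1(U''_{1-3\eps})$. By (E3),
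\[
\|\varphi-\varphi''\|_{C^2(U''_{1-4\eps})}\le\eps^{-C}h^{1+\gamma}\le\min\{h,\tilde h\}.
\]
Thus $M''$ is $(1-4\eps,2\tilde h)$-adapted. By \eqref{e:jump},
\[
|\bH''(q)-\bH(q)|+|\bF''(q)-\bF(q)|\le\eps^{-C}h^{2+\gamma}\le\eps^{-C}h^{\gamma/2}\bH(q).
\]

Let $M'$ be $M''$ rescaled by $q$, and let $h'=\tilde h/\eps\le\eps^\Lambda$. Since $2\bH+\bF\ge\bH$, the last display gives the two logarithmic estimates. It also gives $\bH'(1)\ge\eps^C(h')^2\ge(h')^{2+\gamma/2}$. The remaining properties follow by rescaling the conclusions of Lemma \ref{l:refit}.
\end{proof}

\begin{lemma}\label{l:optimal}
Let $(M,h)$ be an $\eps$-fit. If another reference surface $M^*$ solves the equation and has height at most $h^*$ over $U_{1+\eps}(M)$, then $h^2\le h^*$.
\end{lemma}

\begin{proof}
Comparison with $\bar u$ gives $\|\varphi-\varphi^*\|_{L^1(U_{1+\eps})}\le h^{1+\gamma}+Ch^*$. By (E3),
\[
h^{1+\gamma/4}\le\bH(1)^{1/2}\le C\sup_{\spt T\cap\bC_{1+\eps/2}}|N|\le\eps^{-C}(h^*+h^{1+\gamma}).
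\]
Absorb the last term and use $h\le\eps^\Lambda$.
\end{proof}

In the next statement and its use, $\bC=B_{1/2}\times\R^n$, and the quantities with index $k$ refer to $T_k=T_{0,10^{-k}}$.

\begin{proposition}\label{p:fits}
Let Assumption \ref{a:flat} hold, with $\bar\mu$ small depending on $\alpha$. Then for some $\eps>0$ and all large $k$, the current $T_k$ has an $\eps$-fit $(M_k,h_k)$. With $a_k=\bH_k(1)^{1/2}$, there are a constant $C$ depending on $T$, numbers $\lambda_k\to\lambda>1$, and a summable sequence $\delta_k>0$ such that:
\begin{enumerate}
\item[(a)] $\mu_k+h_k^{\gamma/2}\le\delta_k$, and $|y-\ell(x)|\le\delta_k$ on $\spt T_k\cap(B_1\times\R^n)$;
\item[(b)] $\|\bar u_k-\varphi_k\|_{L^1(B_{1/2})}\le\delta_ka_k$;
\item[(c)] $\int_{\bC}(|N_k|^2+\theta_k^2)\le Ca_k^2$ and $a_k^2\le C\int_{B_{1/8}\times\R^n}|N_k|^2$;
\item[(d)] $\int_{\bC}|K_kz-\lambda_kN_k|^2\le\delta_ka_k^2$.
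\end{enumerate}
\end{proposition}

\begin{proof}
Start from Lemma \ref{l:start} with $\Lambda'=16\Lambda/\alpha$, and let $\eps'=100^{-3/\eps}$. Put $r_{j+1}=(1-10\eps)r_j$ until $r_j^{\alpha/4}\le(\eps')^{2\Lambda}$. Then take one step with ratio in $[\frac1{100},\frac1{10}]$ that lands on a power of $10$, and continue with ratio $\frac1{10}$. We construct fits $(M_j,h_j)$ for $T_{0,r_j}$ by Lemma \ref{l:step}, using the parameter $\eps$ in the first stage and $\eps'$ afterwards. An $\eps$-fit with $h\le(\eps')^\Lambda$ is also an $\eps'$-fit. We must check the hypotheses of that lemma inductively.

Apply Lemma \ref{l:optimal} twice: to the rescaling of $M_0$, which is allowed because the domains are nested, and to the planar surface of $T_{0,r_j}$. This gives
\begin{equation}\label{e:hj}
h_j^2\le\min\{h_0/r_j,\ r_j^\alpha\}\le h_0^{\alpha/4}r_j^{\alpha/2},\qquad\text{so}\qquad h_j\le\eps^{2\Lambda}r_j^{\alpha/4}.
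\end{equation}
Hence $h_j$ is small enough in both stages. With $c=\alpha\gamma/16$, we also have $h_j^{\gamma/4}\le\eps^2r_j^c$. The ratios $r_{j+1}/r_j$ lie in $[\frac1{100},1-10\eps]$, so the recursion for $\mu_j$ yields
\[
\mu_j\le C\eps_1r_j^c,\qquad\sum_j\Big(h_j^{\gamma/4}+(\mu_j+h_j^{\gamma/4})\log\frac{r_j}{r_{j+1}}\Big)\le C(\alpha)\eps_1 .
\]
Choose $\eps_1$ small, depending on $\alpha$. Then the slopes and the $\mu_j$ stay below $\frac34\eps_0$. Moreover \eqref{e:logI} and Lemma \ref{l:step} give $2+\bI_j(1)\le2(2+\bI_0(1))$, so $\bI_j(1)\le3/\eps$. Thus $(r_{j+1}/r_j)^{-\bI_j(1)}$ is at most $\exp(40)\le1/\eps$ in the first stage, and at most $1/\eps'$ afterwards. The induction closes.

Index the second stage by $k$, and allow constants to depend on $\eps'$. By \eqref{e:logI} and Lemma \ref{l:step},
\[
\log(2+\bI_{k+1}(1))+c\int_{1/10}^1\bR_k\,\frac{dr}r\le\log(2+\bI_k(1))+C(\mu_k+h_k^{\gamma/4}).
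\]
The errors are summable and $\bI\ge-1$. So $\bI_k(1)$ converges to some $\lambda$, and the integrals of $\bR_k$ are summable. Almost monotonicity between the endpoints shows that $\bI_k\to\lambda$ uniformly on $[\frac1{10},1]$. By \eqref{e:logH} and Lemma \ref{l:step}, $a_{k+1}/a_k\to10^{1-\lambda}$. Since $a_k\le Ch_k\le C10^{-k\alpha/4}$, we conclude that $\lambda\ge1+\alpha/4$.

Properties (a) and (b) follow from \eqref{e:hj}, the definition of a fit and Assumption \ref{a:flat}. Property (c) follows from \eqref{e:local} and $\bH_k(\frac1{10})\ge c\,\bH_k(1)$. For (d), choose $r\in[\frac34,1]$ at which $\bR_k$ does not exceed its mean on that interval, and put $\lambda_k=\bI_k(r)$. At this radius $\chi\nu\ge c$ on $\spt T_k\cap\bC$. Finally,
\[
KY=K(z-o)/\nu=Kz+O((\mu_k+h_k)\theta_k),
\]
and the error is controlled by (c).
\end{proof}

\section{Frequency pinching and rectifiability}

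With the notation of Proposition \ref{p:fits}, define a nonnegative quadratic form on $\R^{m+n}$ by
\[
\mathfrak q_k(v)=a_k^{-2}\min_{b\in\R}\int_{B_{1/3}\times\R^n}|K_kv-bN_k|^2 .
\]
By (c), these forms are uniformly bounded.

\begin{lemma}\label{l:two}
For large $k$, the second largest eigenvalue of $\mathfrak q_k$ on $\pi$ is bounded below by a positive constant.
\end{lemma}

\begin{proof}
Suppose not. Along a subsequence there are an orthonormal basis $v_1,\dots,v_m$ of $\pi$ and numbers $b_i$ such that
\begin{equation}\label{e:inv}
a_k^{-2}\int_{B_{1/3}\times\R^n}|K_kv_i-b_iN_k|^2\to0\qquad\text{for }i<m .
\end{equation}
Here we used (c) to bound the minimizing values of $b$. By (a), $M_k\to\pi$ in $C^2$ over $B_{1/2}$. Passing to a further subsequence,
\[
a_k^{-2}|N_k|^2\|T_k\|\rightharpoonup\tau,\qquad a_k^{-2}|K_k|^2\|T_k\|\rightharpoonup\sigma
\]
as measures in $B_{1/3}\times\R^n$. Both limits are carried by $\pi$, and $\tau\ne0$ by (c).

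We have $h_k^{2+\gamma}=o(a_k^2)$ and $\mu_k\to0$. So \eqref{e:H} shows that, for every test field $V$ tangent to $\pi$,
\[
\int\dv V\,d\tau=-2\lim_k a_k^{-2}\int N_k\cdot K_kV .
\]
Take $V=fv_i$, $V=fz$ and $V=\nabla f$, and use \eqref{e:inv}, (d) and \eqref{e:O} respectively. In the sense of distributions on $\pi$ we obtain
\[
\partial_i\tau=2b_i\tau\quad(i<m),\qquad z\cdot\nabla\tau=2\lambda\tau,\qquad\Delta\tau=2\sigma .
\]
Since $[\partial_i,z\cdot\nabla]=\partial_i$, the first two identities force $\partial_i\tau=0$, and hence $b_i=0$.

Put $t=z\cdot v_m$. Now \eqref{e:inv} and (d) show that $\sigma$ is the limit of $a_k^{-2}|K_kv_m|^2\|T_k\|$, and that $t^2\sigma=\lambda^2\tau$. Also $t\partial_t\tau=2\lambda\tau$. Therefore
\[
2\lambda(2\lambda-1)\tau=t^2\partial_t^2\tau=2t^2\sigma=2\lambda^2\tau .
\]
This is impossible, because $\tau\ne0$ and $\lambda>1$.
\end{proof}

The following consequence of Theorem \ref{t:jones} requires no measurability of its data.

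\begin{lemma}\label{l:criterion}
Let $E\subset\R^{m+n}$ be bounded, let $d\ge1$, and let $r_k=10^{-k-2}$. Suppose that for $k\ge k_0$ and $p\in E$ we are given affine $d$-planes $L_k(p)$ and numbers $\delta_k(p)\ge0$, with $\sup_{p\in E}\sum_k\delta_k(p)<\infty$. Suppose also that
\[
\dist^2(p',L_k(p))\le Cr_k^2\big(\delta_k(p)+\delta_k(p')\big)\qquad\text{for }p,p'\in E,\ |p-p'|\le r_k .
\]
Then $E$ is countably $d$-rectifiable.
\end{lemma}

\begin{proof}
Take a maximal $r_k/10$-separated subset of $\R^{m+n}$. Let $\mathcal B_k$ consist of the open balls of radius $r_k/2$ that are centered in this set and meet $E$. For $B\in\mathcal B_k$ put $L_B=L_k(p_B)$, where $p_B\in E\cap B$ minimizes $\delta_k$ on $E\cap B$ up to $2^{-k}$. By bounded overlap, the function
\[
G(z)=\sum_k\sum_{B\in\mathcal B_k}\mathbf 1_B(z)\,r_k^{-2}\dist^2(z,L_B)
\]
is bounded on $E$. It is lower semicontinuous, so it is bounded on $\overline E$.

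Let $F\subset\overline E$ be a Borel set with $\Hc^d(F\cap\bB_r(z))\le Cr^d$ for all $z$ and $r$. Every ball of radius at most $r_k/4$ centered in $F$ lies in some $B\in\mathcal B_k$. Hence the integral over $F$ of the expression in Theorem \ref{t:jones}(a) is at most
\[
C+C\sum_k\sum_{B\in\mathcal B_k}\frac{\Hc^d(F\cap B)}{r_k^{d+2}}\int_{F\cap B}\dist^2(\cdot,L_B)\,d\Hc^d\le C+C\int_FG\,d\Hc^d<\infty .
\]
So $F$ is countably $d$-rectifiable. By the upper density theorem, every closed subset of $\overline E$ of finite $\Hc^d$ measure is a countable union of such sets $F$, up to a null set. Theorem \ref{t:jones}(b) concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:flat}}
Apply Proposition \ref{p:fits} and Lemma \ref{l:two} at every $p\in\mathfrak F$. We index the scales so that $k$ corresponds to $T_{p,10^{-k}}$ for the original current. For large $k$, the localized current agrees over $B_1$ with the part of $T_{p,10^{-k}}$ in $\{|y|<1\}$, and that part lies in $\{|y|\le\frac12\}$.

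Split $\mathfrak F$ into countably many bounded sets $E$ on which the following are uniform: the multiplicity $Q$, the coordinates, the first admissible index $k$, the constants in these two results, and bounds for $\lambda_k$ and $\sum_k\delta_k$. It suffices to check the hypothesis of Lemma \ref{l:criterion} for one such set, with $d=m-2$. Constants may now depend on $E$.

Let $V_k(p)\subset\pi$ be spanned by eigenvectors for the $m-2$ smallest eigenvalues of $\mathfrak q_k|_\pi$, and put $L_k(p)=p+V_k(p)$. Let $p'\in E$ be such that $v=10^k(p'-p)$ satisfies $|v|\le\frac1{100}$. We work with $T_{p,10^{-k}}$ and drop the index $k$. Primes denote the objects attached to $p'$, translated by $v$. We must show that
\begin{equation}\label{e:goal}
\dist^2(v,V)\le C(\delta+\delta').
\end{equation}
We may assume that $\delta+\delta'$ is small.

Over $B_{2/5}$ the two surfaces solve the same equation, and by (b) they approximate the same average. So (E3) and \eqref{e:stable} give
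\[
|N-N'|+|K-K'|\le C(\delta a+\delta'a')\qquad\text{on the support over }B_{1/3}.
\]
By (c), $a'\le Ca+C\delta'a'$, and therefore $a'\le Ca$. Property (d) holds at both points, with $z-v$ in place of $z$ at $p'$. We subtract, using
\[
Kv-(\lambda_k-\lambda_k')N=(Kz-\lambda_kN)-\big(K(z-v)-\lambda'_kN\big).
\]
This gives $\mathfrak q(v)\le C(\delta+\delta')$. By (a), the point $v$ of the support lies within $\delta$ of $\pi$. Hence its projection onto $\pi$ satisfies the same bound for $\mathfrak q$, and Lemma \ref{l:two} yields \eqref{e:goal}.

This proves Theorem \ref{t:flat}, and with it Theorem \ref{t:main}. \qed

\end{document}
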